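\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\numberwithin{equation}{section}

\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\renewcommand{\AA}{\mathbf{A}}
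\newcommand{\f}{\mathrm{f}}
\newcommand{\Af}{\AA_{\f}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\dd}{\,\mathrm{d}}

\title[Period relations for $\GSp_4$]{Oda's period relations and critical spin $L$-values\\ for $\GSp_4$ over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A generic cohomological cusp form on $\GSp_4$ over a real quadratic field contributes a Hodge structure of rank 16 to the cohomology of a Hilbert--Siegel sixfold. The plectic conjecture predicts that this is a tensor product of two Hodge structures of rank 4. Under conditions on the weight, central character and root number, we prove the resulting factorisation of the period matrices, up to signs. We then show that the critical values of the spin $L$-function are algebraic multiples of the Deligne periods of the two factors.
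\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Loeffler, Pilloni, Skinner and Zerbes \cite{LPSZ} constructed $p$-adic spin $L$-functions for $\GSp_4$, as a step towards the Bloch--Kato conjecture. Their interpolation formula involves periods $\Omega^\pm_\Pi$ which are defined using the $L$-values themselves. The conjectures of Deligne \cite{De}, Coates--Perrin-Riou and Bloch--Kato all call for something different: determinants of integrals of algebraic differential forms over topological cycles.

Over a totally real field there is a further difficulty, because the Hilbert--Siegel variety does not carry the rank 4 motive. It carries what should be its tensor induction. The plectic conjecture of Nekov\'a\v{r} and Scholl \cite{NS} predicts that the period matrices of this object factorise over the real places, and Deligne's periods should be read off from the factors.

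For $\GL_2$ this factorisation goes back to Oda \cite{Od}. In that case the eigenspaces of the partial complex conjugations are lines, so the relations are monomial, and every period involved is an $L$-value. For $\GSp_4$ over a real quadratic field the eigenspaces have dimension 4. Each has a $4\times4$ period matrix, whose entries are not $L$-values, and the prediction confines this matrix to a 7-dimensional subvariety of $\GL_4$. In this paper we prove these relations.

\subsection{Our results}

Let $F$ be a real quadratic field, with real places $\tau=1,2$. Let $\Pi$ be a globally generic cuspidal automorphic representation of $\PGSp_4(\AA_F)$, of any conductor. We assume throughout that:
\begin{itemize}
\item the transfer of $\Pi$ to $\GL_4$ is cuspidal;
\item at both real places $\Pi$ is cohomological of weight $(r_1,r_2)$, with $r_1\geq r_2\geq2$;
\item the root number of $\Pi$ is $+1$.
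\end{itemize}
(Since we may replace $\Pi$ by a quadratic twist, it is enough that one such twist has root number $+1$.)

Let $H$ be the $\Pi$-part of the Betti cohomology in degree 6 of the Hilbert--Siegel variety, with coefficients in the corresponding local system of $\Qb$-vector spaces of weight zero. It has dimension 16, and carries two commuting partial complex conjugations $c_1,c_2$. Put $E=\{\pm1\}^2$, and for $\eps\in E$ let $H_\eps$ be the 4-dimensional subspace where $c_\tau=-\eps_\tau$.

The space $H\otimes\CC$ is a sum of sixteen Hodge lines. They are the translates under $c_1,c_2$ of four lines $\CC\omega_J$, $J\in E$, where $\omega_J$ is a differential form of type $(2,1)$ in the $\tau$-th variable if $J_\tau=+$, and of type $(3,0)$ if $J_\tau=-$. Write $\|\omega\|^2=|\langle\omega,\bar\omega\rangle|$ for the norm given by Poincar\'e duality. We choose the $\omega_J$ so that
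\begin{itemize}
\item each is \emph{real}, meaning that $\bar\omega_J=c_1c_2\omega_J$;
\item $\omega_{++}$ and $\omega_{--}$ define $\Qb$-rational classes in coherent cohomology;
\item $\|\omega_{+-}\|\,\|\omega_{-+}\|=\|\omega_{++}\|\,\|\omega_{--}\|$.
\end{itemize}
Given a $\Qb$-basis of $H_\eps$, let $\Per_\eps\in\GL_4(\CC)$ be the matrix whose $J$-th column gives the coordinates of the projection of $\omega_J$ to $H_\eps\otimes\CC$. These four matrices determine the Hodge structure of $H$.

\begin{ltheorem}\label{thmA}
There are matrices $P_1^+,P_1^-,P_2^+,P_2^-\in\GL_2(\CC)$, and $\Qb$-bases of the spaces $H_\eps$, such that for every $\eps\in E$ we have
\[ \Per_\eps=\left(P_1^{\eps_1}\otimes P_2^{\eps_2}\right)\cdot D_\eps, \]
where $D_\eps$ is diagonal with entries $\pm1$.
\end{ltheorem}

The number $\Omega^\eps=\det P_1^{\eps_1}\cdot\det P_2^{\eps_2}$ is a square root of $\pm\det\Per_\eps$, so it is well-defined modulo $\Qb^\times$.

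\begin{ltheorem}\label{thmB}
Let $\chi$ be a Hecke character of $F$ of finite order, let $j$ be an integer with $|j|\leq\frac{r_1-r_2}{2}$, and put $\eps_\tau=(-1)^j\chi_\tau(-1)$. Then
\[ L(\tfrac12+j,\Pi\otimes\chi)\in\Qb\cdot\pi^{4(j-1)}\cdot\det P_1^{\eps_1}\cdot\det P_2^{\eps_2}. \]
For each $\eps$, some of these values are non-zero.
\end{ltheorem}

Here $L(s,-)$ is the spin $L$-function without its $\Gamma$-factors, and the points $\frac12+j$ are all of its critical points. This is the formula predicted by Deligne. Indeed, suppose $M$ is a motive over $F$ of weight 3 with $L$-function $L(s-\frac32,\Pi)$, and $P_\tau^\pm$ is the period matrix of the first half of its Hodge filtration on the $\mp$-eigenspace at $\tau$. Then $c_\tau^\pm(M)\in\Qb^\times\pi^{-6}\det P_\tau^\pm$, and the Tate twist by $2+j$ contributes $\pi^{4+2j}$ at each place.

We stress what is not proved. We do not determine the signs $D_\eps$, so we obtain the period relations but not an isomorphism of Hodge structures. We do not construct the motive $M$. Nor do we identify the number fields containing the algebraic factors.

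\subsection{Outline of the construction}

In \S\ref{sec:cycles} we detect classes in $H_\eps$ by integrating them over totally real cycles, weighted by a quadratic character of sign $\eps$. These integrals are Fourier coefficients of a theta lift to the metaplectic group $\Mp_4$, whose additive character depends on $\eps$. In \S\ref{sec:generic} we show that the four characters can be chosen so that all four lifts are non-zero and have the same image.

In \S\ref{sec:compare} we deduce that the four spaces $H_\eps$ are identified with a single $\Qb$-vector space $W$. These identifications are not morphisms of Hodge structures: changing $\eps_\tau$ exchanges the types $(3,0)$ and $(2,1)$ at $\tau$. Their matrix entries are governed by a formula of Kohnen--Zagier type.

Poincar\'e duality between $H_\eps$ and $H_{-\eps}$ now becomes a bilinear form on $W$ for which the Hodge lines are isotropic. We show in \S\ref{sec:final} that this form is symmetric, except in a degenerate case which can be treated directly. A 4-dimensional quadratic space over $\Qb$ is a tensor product of two planes, and Theorem \ref{thmA} follows. This is the step which needs $[F:\QQ]=2$. The same formula gives the ratios of the $\Omega^\eps$. Their products are Petersson norms, which we compute in \S\ref{sec:norms}.

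\subsection{Relation to other work}

For Hilbert modular forms, period relations were established by Oda \cite{Od}, Shimura \cite{Sh}, Yoshida \cite{Yo} and others; see \cite{GM} for recent work. We know of no earlier factorisation of period matrices for stable cusp forms when the eigenspaces have dimension greater than 1.

Algebraicity of spin $L$-values is known in terms of the ``occult'' periods of Harris \cite{Ha}, the coherent Whittaker periods of \cite{LPSZ}, and the Betti--Shalika periods on $\GL_4$ of Grobner--Raghuram \cite{GR}. These are defined through automorphic models. The new point in Theorem \ref{thmB} is that the period is built from integrals over cycles on an algebraic variety.

Several of our tools are borrowed. The link between cycle integrals and metaplectic forms is due to Shintani. The formula of \S\ref{sec:compare}, with its genus-character test functions, is modelled on Kohnen's work \cite{Ko}. In \S\ref{sec:generic} we use Howe's method for locating Fourier coefficients \cite{Ho} and the root exchange of \cite{GRS}. The idea of fixing an archimedean constant by comparison with Yoshida lifts is taken from Chen \cite{Ch}. Like \cite{LPSZ}, we rely on Arthur's classification \cite{Ar}.

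\section{Preliminaries: Groups and cohomology}

We write $x\sim y$ if $x\in\Qb^\times y$, and $x\doteq y$ if $x$ is a positive real algebraic multiple of $y$. Let $\cO$ be the ring of integers of $F$, $\cO_+^\times$ its group of totally positive units, $\AA$ its ad\`eles, and $\psi$ the standard character of $F\bs\AA$. We put $[G]=G(F)\bs G(\AA)$. Haar measures at finite places give algebraic volumes to open compact subgroups.

\subsection{Groups}

Let $V$ be the quadratic space with basis $e,e_1,e_0,e_1',e'$, whose non-zero products are $(e,e')=(e_1,e_1')=(e_0,e_0)=1$. Put $V_0=\langle e_1,e_0,e_1'\rangle$, $G=\SO(V)\cong\PGSp_4$ and $G_0=\SO(V_0)$. Let $t(a)$ multiply $e,e'$ by $a,a^{-1}$, and let $s(a)$ do the same to $e_1,e_1'$. The Siegel parabolic is the stabiliser of $Fe$. Its unipotent radical $N$ consists of the elements $n(y)$, $y\in V_0$, where
\[ n(y)e=e,\qquad n(y)T=T-(T,y)e\quad(T\in V_0),\qquad n(y)e'=e'+y-\tfrac12(y,y)e. \]
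We write $G_T$ for the stabiliser of $T$ in $G_0$. For $d\in F^\times$, we use $\chi_d$ both for the quadratic character of $F(\sqrt d)/F$ and for its composite with the spinor norm.

A form $f$ on $[G]$ has Fourier coefficients $f_T(g)=\int_{[V_0]}f(n(y)g)\psi(-(T,y))\dd y$. For $\Phi\in C_c^\infty(V_0(\Af))$, let $[\Phi]$ be the element of the Hecke algebra of $N(\Af)$ with Fourier transform $\Phi$. Thus
\begin{equation}\label{eq:mult}
([\Phi]f)_T(ht(a))=\Phi(h_\f^{-1}T)\,f_T(ht(a))\qquad(h\in G_0(\AA),\ a\in F_\infty^+).
\end{equation}

\subsection{Cohomology}\label{sec:coh}

Let $K=\SO(3)\times\SO(2)\subset G(\RR)^\circ$ be the stabiliser of $\langle e+e',e_1+e_1',e_0\rangle$, and let $\mathfrak g=\mathfrak k\oplus\fp$ be the complexified Cartan decomposition. Let $V_r$ be the algebraic representation of highest weight $(r_1,r_2)$. The corresponding $L$-packet of $G(\RR)$ consists of a generic discrete series $\Pi^+$ and a holomorphic one $\Pi^-$. On $G(\RR)^\circ$ we have $\Pi^\pm=D^\pm\oplus\overline{D^\pm}$, where $D^+$ contributes in type $(2,1)$ and $D^-$ in type $(3,0)$. We fix invariant inner products, and generators $\xi^\pm$ of $\Hom_K(\bigwedge^3\fp\otimes V_r,D^\pm)$.

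Forms in $D^-$ have Fourier coefficients supported, along the identity component of the Siegel Levi, in one half of the cone $(T,T)<0$. Changing the signs of $e_1,e_1'$ if necessary, we assume it is the half containing $e_1-e_1'$.

The representation $\Pi$ is tempered at every place \cite{Ca}. For $J\in E$, let $\cM^J$ be the space of equivariant maps from $\Pi^J=\Pi^{J_1}\otimes\Pi^{J_2}\otimes\Pi_\f$ to cusp forms. By \cite{Ar} it is a line. As the transfer to $\GL_4$ is cuspidal, $\Pi_\f$ does not occur in boundary cohomology, and the $\Pi^J$ account for all of its occurrences.

We take $H$ to be the $\Pi$-eigenspace in $H^6_c$ at the minimal paramodular level, where $\Pi_\f$ has a unique newvector \cite{RS}. A vector of $\Pi_\f$ is \emph{algebraic}, or \emph{real}, if it is a combination of translates of the newvector with algebraic, or real, coefficients. We also view $H\otimes\CC$ as the space of equivariant maps from $\Pi_\f$ to cohomology at infinite level. The involution $c_\tau$ is right translation by $t(-1)_\tau$.

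An element $\iota\in\cM^J$ gives a class $\omega(\iota)\in\CC\omega_J$, by composition with $\xi^{J_1}\otimes\xi^{J_2}$. We fix $\iota^J\in\cM^J$ of Petersson norm 1 such that $\omega(\iota^J)$ is real. The cup product is computed one real place at a time, so there are constants $\kappa(\pm)\neq0$ with
\begin{equation}\label{eq:poincare}
\langle\omega(\iota^J),c_1c_2\,\omega(\iota^{J'})\rangle=\delta_{J,J'}\,\kappa(J_1)\kappa(J_2).
\end{equation}
These numbers are real, so $\kappa(+)/\kappa(-)\in\RR$.

\section{Totally real cycles}\label{sec:cycles}

In this section we define the cycles, and show that their periods can be expanded in terms of Bessel periods.

\subsection{Test vectors at $\infty$}

Let $\fl$ be the complexified Lie algebra of $G_0(\RR)\times t(\RR^\times)$, and $X_0$ a real generator of $\bigwedge^3(\fl\cap\fp)$. Let $u\in V_r$ be the Cartan product of $r_2$ copies of $e'$ and $\frac{r_1-r_2}{2}$ copies of $e\wedge e'$. It is fixed by $G_0$, and $t(a)u=a^{-r_2}u$. We put $v^\pm=\xi^\pm(X_0\otimes u)$ and $v^J=v^{J_1}\otimes v^{J_2}$.

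\begin{lemma}\label{lem:test}
The vector $v^\pm$ is non-zero. A linear functional on $D^\pm$ which is an eigenvector for $\fl$ and kills $v^\pm$ is zero.
\end{lemma}

\begin{proof}
The involution $\Ad t(-1)$ has fixed algebra $\fl$. It acts by $-1$ on the compact Cartan subalgebra spanned by $(e+e')\wedge e_0$ and $(e-e')\wedge(e_1-e_1')$. Let $\mathfrak b$ be the Borel subalgebra containing this Cartan which is attached to $D^\pm$, and $\mathfrak u$ its nilradical. Then $\mathfrak g=\fl\oplus\bar{\mathfrak b}$. It follows that $X_0$ is not orthogonal to $\bigwedge^3(\mathfrak u\cap\fp)$, and that $u$ is not orthogonal to the highest weight line of $V_r$. The tensor product of these two lines generates the $K$-type onto which $\xi^\pm$ projects \cite{VZ}. Hence $v^\pm\neq0$. It spans the weight zero line of the minimal $K$-type $\delta$ for the group $K\cap G_0=\SO(2)$.

Since $\fp=(\fl\cap\fp)\oplus\fp^-$, we have $D^\pm=U(\fl)\Sym(\fp^-)\delta$. For $D^-$ this finishes the proof, as $\fp^-\delta=0$.

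For $D^+$, identify $\fp^\pm$ with the binary forms of degree 2 in $X,Y$, and $\delta$ with those of degree $n=r_1+r_2+4$, so that $\SO(2)$ acts diagonally. The $K$-types of $D^+$ have highest weights in $(r_1+3,-r_2-1)+\mathbf N(2,0)+\mathbf N(1,1)+\mathbf N(0,-2)$. So the action of $\fp^-$ on $\delta$ factors through multiplication of forms, and the action of $\fp^+$ kills
\[ X^2\otimes Y^2g-2XY\otimes XYg+Y^2\otimes X^2g\qquad(\deg g=n-2). \]
Modulo $\fl\cap\fp$, the elements $X^2,XY,Y^2$ of $\fp^+$ are congruent to $-X^2,XY,-Y^2\in\fp^-$. Therefore $x\cdot v\in(\fl\cap\fp)\delta$ whenever $x\in\fp^-$ and $v\in\delta$ are monomials whose product is divisible by $X^2Y^2$.

A monomial $x_1\cdots x_k\cdot v$ of weight zero with $k\geq1$ always has such a factor $x_i$. Indeed, either $X^2Y^2\mid v$; or $X^3\mid v$ and some $x_i=Y^2$; or $Y^3\mid v$ and some $x_i=X^2$. So the monomial lies in $U(\fl)U_{k-1}(\mathfrak g)\delta$. An eigenfunctional kills all vectors of non-zero weight, and we conclude by induction on $k$.
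\end{proof}

\subsection{The cycles}

Let $d\in F^\times$ have sign $\eps\in E$. For a cusp form $f$, choose a finite-index subgroup $U\subset\cO_+^\times$ such that $t(U)_\f$ fixes $f$, and put
\[ \mathcal P_d(f)=\frac1{[\cO_+^\times:U]}\int_{U\bs F_\infty^+}\int_{[G_0]}f(ht(a))\,\chi_d(h)\,\mathrm N(a)^{r_2}\dd h\dd^\times a. \]
For $\iota\in\cM^J$ and $w\in\Pi_\f$ we set $p_d(\iota;w)=\mathcal P_d(\iota(v^J\otimes w))$.

Normalise the archimedean measure using $X_0$. Then $p_d(\iota;w)$ is, up to an algebraic factor, the pairing of $\omega(\iota)(w)$ with a Borel--Moore 6-cycle. This cycle is the image of $G_0(\AA)\,t(F_\infty^+)$, carrying the flat section $\chi_d\cdot(u\otimes u)$. We have $t(-1)=s(-1)k_0$, where $k_0\in K$ reverses the orientation of $\fl\cap\fp$. So $c_\tau$ multiplies the cycle by $-\eps_\tau$, and we obtain:

\begin{proposition}\label{prop:cycle}
The functional $p_d(\iota;-)$ depends only on the projection of $\omega(\iota)$ to $H_\eps\otimes\CC$. The resulting map $H_\eps\otimes\CC\to\Pi_\f^*$ sends $H_\eps$ to functionals taking algebraic values on algebraic vectors.\qed
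\end{proposition}

\subsection{Isolating a discriminant}

For $T\in V_0$ with $(T,T)\neq0$, put $B_{d,T}(f)=\int_{[G_T]}f_T(h)\chi_d(h)\dd h$, and
\[ \cB_{d,T}(\iota;w)=\int_{F_\infty^+}\int_{G_T(F_\infty)\bs G_0(F_\infty)}\chi_d(h)\,B_{d,T}\big(ht(a)\,\iota(v^J\otimes w)\big)\,\mathrm N(a)^{r_2}\dd h\dd^\times a. \]

\begin{lemma}\label{lem:limit}
This integral converges absolutely. Suppose that $t(U)$ fixes $[\Phi]w$, and let $1_\fn$ be the indicator function of $\{T':(T',T')\in(T,T)U^2+\fn\widehat\cO\}$. As the ideal $\fn$ becomes more and more divisible,
\[ \lim_\fn\,p_d(\iota;[1_\fn\Phi]w)\doteq\int_{G_T(\Af)\bs G_0(\Af)}\Phi(h^{-1}T)\,\chi_d(h)\,\cB_{d,T}(\iota;hw)\dd h. \]
\end{lemma}

\begin{proof}
We claim that $\mathcal P_d(f)$ still converges if $f$ is replaced by $\sum_{T'}|f_{T'}|$. Up to compact sets, we can take $a=y$ and $h=s(\eta)$, with real scalars $y>0$ and $\eta\geq1$. The $T'$ which occur lie in a fixed lattice, which we equip with the norm $\|T'\|=y\,|s(\eta)^{-1}T'|$. All derivatives of $f$ are bounded, and decay rapidly as $y\to\infty$, uniformly in $h$. So Parseval's formula gives
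\[ \sum_{T'}(1+\|T'\|)^{2A}|f_{T'}(ht(a))|^2\ll_A(1+y)^{-2A}. \]
For large $A$ we also have
\[ \sum_{T'}(1+\|T'\|)^{-2A}\ll\Big((1+\tfrac1{y\eta})(1+\tfrac1y)(1+\tfrac\eta y)\Big)^2\ll\eta^2(1+y^{-6}). \]
By Cauchy--Schwarz, $\sum|f_{T'}|\ll\eta(1+y^{-3})(1+y)^{-A}$. This is integrable against $\eta^{-2}y^{2r_2}\dd^\times\eta\dd^\times y$, because $r_2\geq2$.

We now use \eqref{eq:mult} and dominated convergence. By Chevalley's theorem, $U^2$ is closed in $F^\times$ for the congruence topology. So the terms which survive are those with $(T',T')\in(T,T)U^2$. They form the orbit of $T$ under $U\times G_0(F)$, and unfolding gives the formula.
\end{proof}

\section{Generic cusp forms on $\Mp_4$}\label{sec:generic}

In this section we construct four cuspidal representations of $\Mp_4(\AA)$, each of which is a theta lift from $G$ in four different ways.

\subsection{A local-global principle}

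The positive roots of $\Sp_4$ are $\alpha_1\pm\alpha_2$, $2\alpha_1$, $2\alpha_2$, with root groups $U_\alpha$. We parametrise $U_{\alpha_1-\alpha_2}$ as $\lambda(x)$. For a symmetric matrix $Q$, let $\Psi_Q$ be the Siegel--Fourier coefficient of a form $\Psi$ for the character $\psi(\frac12\tr Qb)$. We say \emph{$d$-generic} for generic with respect to a character which is $\psi(db/2)$ on the long simple root group, both for $\Mp_4$ and for $\SL_2$. Let $\omega^{(m)}$ be the Weil representation of the Jacobi group on which $U_{2\alpha_1}$ acts by $\psi(mb/2)$.

\begin{lemma}\label{lem:FJ}
Let $v$ be an odd finite place where $\psi$ is unramified. Let $\Sigma_v$ be an irreducible unramified genuine representation of $\Mp_4(F_v)$, and $\rho_v$ an infinite-dimensional irreducible representation of $\SL_2(F_v)$. If there is a non-zero map $\Sigma_v\otimes\overline{\omega^{(m)}}\to\rho_v$ equivariant for the Jacobi group, then $\rho_v$ is $(-m)$-generic.
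\end{lemma}

\begin{proof}
By the Iwasawa decomposition, after multiplying $m$ by a square we may assume that the map is non-zero on $s^0\otimes\overline{\omega^{(m)}}$, with $s^0$ spherical. The image of this space is stable under $\SL_2(\cO_v)$, and the integral upper unipotent group acts on it through characters $\psi(-mx^2b/2)$.

If one of these is non-trivial, then $\rho_v$ is $m'$-generic for some $m'\in-mx^2+\cO_v\subset-mF_v^{\times2}$. Otherwise $\SL_2(\cO_v)$ acts trivially on the image. Then $\omega^{(m)}$ has a spherical vector, so $m$ has even valuation. Also $\rho_v$ is spherical, so it is generic for all characters of even conductor.
\end{proof}

\begin{proposition}\label{prop:generic}
Let $\Sigma$ be an irreducible genuine cuspidal representation of $\Mp_4(\AA)$. Let $S$ be a finite set of finite places, containing those above $2$ and those where $\Sigma$ or $\psi$ ramifies. Suppose that $\Sigma_v$ is $1$-generic for $v\in S$, and generic for some character at each real place. Then $\Sigma$ is globally $d$-generic for some $d$ which is a square at every $v\in S$.
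\end{proposition}

\begin{proof}
Put $R=U_{2\alpha_1}U_{\alpha_1+\alpha_2}$, $X=U_{\alpha_1-\alpha_2}$ and $Y=U_{2\alpha_2}$. The matrix $Q_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ gives a character of $RY$. We extend its restriction to $R$ trivially to $RX$. The commutator puts $X$ and $Y$ in duality, and $RXU_{-2\alpha_2}$ is a Weyl conjugate of the standard maximal unipotent subgroup. We take Whittaker functionals with respect to this conjugate.

\emph{Step 1: local vectors.} For $v\in S$, choose a vector on which the $1$-Whittaker functional is non-zero. Averaging over a large compact subgroup of $U_{-2\alpha_2}$ against the character, we get such a vector $u_v'$ which is killed by every $d$-Whittaker functional with $d\notin F_v^{\times2}$. Let $u_v$ be the average of $u'_v$ over a compact subgroup of $X$ so large that its annihilator $Y_0\subset Y$ fixes $u_v'$. Every $RX$-equivariant functional $\ell$ then satisfies
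\begin{equation}\label{eq:uv}
\ell(yu_v)=1_{Y_0}(y)\,\ell(u_v')\qquad(y\in Y).
\end{equation}
Integrating over $y$, we see that $u_v$ has non-zero image in the twisted Jacquet module for $Q_0$. So $u_v$ stays non-zero when its Siegel--Fourier spectrum is cut off to any neighbourhood of $Q_0$.

At a real place, a Whittaker function restricted to $RY$ is a tempered distribution with spectrum in $Q_0+\RR\diag(0,1)$. So some smooth vector stays non-zero when cut off to the indefinite matrices.

Let $\mathcal S\subset\Sigma$ be the space of smooth vectors whose component at $S$ is $\bigotimes u_v$.

\emph{Step 2: either the proposition holds, or $\Psi_{Q_0}(1)\neq0$ for some $\Psi\in\mathcal S$.} For this step we conjugate by a fixed element of $\GL_2(F)$, so that $Q_0$ becomes $\diag(1,-1)$. By weak approximation, the cut-off forms from Step 1 do not vanish on the group of points away from $S\cup\infty$. So $\Psi_Q(1)\neq0$ for some $\Psi\in\mathcal S$ and some totally indefinite $Q$, as close as we wish to $\diag(1,-1)$ at $S$. Completing the square, we have $\Psi_{\diag(m,m')}(\lambda(x_0))\neq0$, where $(m,m',x_0)$ is close to $(1,-1,0)$ at $S$ and $mm'$ is totally negative.

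Let $\mathsf f$ be the Fourier--Jacobi coefficient of $\Psi$ attached to $\phi\in\omega^{(m)}$. It is a rapidly decreasing function on $[\SL_2]$, with Fourier coefficients
\begin{equation}\label{eq:FJ}
\mathsf f_n(g)=\int_\AA\Psi_{\diag(m,n)}(\lambda(x)g)\,\overline{\omega^{(m)}(g)\phi(x)}\dd x .
\end{equation}
At $v\in S$ we take $\phi_v$ to be the indicator function of an ideal so small that the corresponding $\lambda(x)$ fix $u_v$. We choose the other components so that $\mathsf f_{m'}(1)\neq0$.

Suppose $\mathsf f$ is not cuspidal. Then the coefficient for $\diag(0,m)$ is non-zero on $\Sigma$. Its constant term along $X$ vanishes by cuspidality, so $\Sigma$ is $m$-generic. As $m$ is a square at $S$, the proposition holds.

Suppose $\mathsf f$ is cuspidal. Its projection $\mathsf f^\rho$ to some irreducible $\rho$ has $\mathsf f^\rho_{m'}(1)\neq0$. Then $\rho_v$ is $(-m)$-generic for every $v$: at $S\cup\infty$ because $-m'/m$ is a square, and elsewhere by Lemma \ref{lem:FJ}. By the multiplicity one theorems for $\SL_2$ \cite{Ra}, $\rho$ is globally $(-m)$-generic, and no other cuspidal representation nearly equivalent to it is so.

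We claim that $\mathsf f_{-m}$ is not identically zero on $\SL_2(\AA^S)$. If it were, the same would hold for the projection of $\mathsf f$ to the $\rho^S$-isotypic part, which lies in the closed span of its $\SL_2(\AA^S)$-translates. It would therefore hold for $\mathsf f^\rho$. So the $(-m)$-Whittaker functional of $\rho_S$ would kill $\mathsf f^\rho$. But this functional differs from the $m'$-Whittaker functional by a diagonal element close to 1, which fixes $\mathsf f$. This contradiction proves the claim.

By \eqref{eq:FJ}, the coefficient for $\diag(m,-m)$ at the identity is non-zero on $\mathcal S$. The rational matrix $\frac12\left(\begin{smallmatrix}m+1&m-1\\m-1&m+1\end{smallmatrix}\right)$ carries $\diag(1,-1)$ to $\diag(m,-m)$ and is close to 1 at $S$. This completes Step 2.

\emph{Step 3.} By root exchange \cite[\S7.1]{GRS}, $\Psi_{Q_0}(1)$ is the integral over $Y(\AA)$ of the $RX$-coefficient of $\Psi$. By \eqref{eq:uv}, the $RX$-coefficient is non-zero on some vector whose component at $S$ is $\bigotimes u_v'$. Expand it along $U_{-2\alpha_2}$. The constant term vanishes by cuspidality, and the other terms are $d$-Whittaker coefficients. By the choice of $u_v'$, only those with $d$ a square at $S$ can be non-zero.
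\end{proof}

\subsection{Theta lifts}

Let $\omega_d$ be the Weil representation of $\Mp_4\times G$ on Schwartz functions on $V^2$, in which the Siegel unipotent $b$ acts by $\psi\big(\tr(b\,(x_i,x_j))/2d\big)$. We write $\theta_d(\varphi,f)$ for the theta lift of $f\cdot\chi_d$, and use $\theta_d$ also for the local lift, including the twist. We need the following known results.
\begin{enumerate}[(T1)]
\item The local lifts are non-zero and injective on isomorphism classes. At finite places, $\theta_1$ takes tempered generic representations to $1$-generic ones \cite{GS}. At a real place, $\Sigma^\pm=\theta_1(\Pi^\pm)$ are the two generic discrete series with the given infinitesimal character \cite{AB}. They are complex conjugate, so $\theta_{-1}(\Pi^\pm)=\Sigma^\mp$.
\item The lift $\theta_d(\Pi^J)$ is cuspidal, and is non-zero if and only if $L(\frac12,\Pi\otimes\chi_d)\neq0$. In that case it is irreducible. Its Petersson product is a constant times this $L$-value times a product of local Hermitian forms \cite{GQT,Ya}.
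\item A globally $d$-generic cuspidal representation of $\Mp_4$ has a non-zero, globally generic lift to $G$ under $\omega_d$ \cite{Fu}.
\item Put $\Sigma_\f=\theta_1(\Pi_\f)$. Since $\Pi$ has root number $+1$, each $\Sigma^I=\Sigma^{I_1}\otimes\Sigma^{I_2}\otimes\Sigma_\f$, $I\in E$, occurs exactly once in the discrete spectrum (\cite[Theorem 1.4]{GI}, together with \cite{Is}). Being tempered at infinity, it is cuspidal.
\end{enumerate}

Fix a finite set $S$ of finite places containing those above 2 and those where $\Pi$ or $\psi$ ramifies, large enough that the ring $\cO_S$ of $S$-integers is principal.

\begin{corollary}\label{cor:theta}
There are pairwise coprime squarefree elements $d_\eps\in\cO_S$, for $\eps\in E$, with the following properties: $d_\eps$ has sign $\eps$ and is a square at each $v\in S$; the value $L_\eps=L(\frac12,\Pi\otimes\chi_{d_\eps})$ is positive; and
\[ \theta_{d_\eps}(\Pi^J)=\Sigma^{\eps J}\qquad\text{for all }J\in E. \]
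\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:generic} to each $\Sigma^\eps$ in turn, adding to $S$ the primes dividing the elements already chosen. We obtain $d$ such that $\Sigma^\eps$ is $d$-generic. By (T3) it has a non-zero generic lift to $G$. This lift is cuspidal, because a tempered representation cannot come from a smaller orthogonal group. It is nearly equivalent to $\Pi\otimes\chi_d$, and so equal to it by rigidity for generic representations \cite{JS}.

Thus $\Sigma^\eps=\theta_d(\Pi)$. By (T1) the sign of $d$ is $\eps$. By (T2) we have $L_\eps\neq0$, and $L_\eps\geq0$ by \cite{LR}. Now (T2) shows that every $\theta_d(\Pi^J)$ is non-zero. It is isomorphic to $\Sigma^{\eps J}$ by (T1), and equal to it by (T4).
\end{proof}

From now on we write the subscript $\eps$ in place of $d_\eps$.

\section{Comparison of the four lifts}\label{sec:compare}

\subsection{Cycle integrals as Fourier coefficients}\label{sec:beta}

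For $\Psi\in\Sigma^I$, let
\[ \cZ(\Psi)=\frac1{[\cO_+^\times:U]}\int_{U\bs F_\infty^+}\Psi_{Q_0}\big(\diag(a,a^{-1})\big)\,\mathrm N(a)^{r_2}\dd^\times a, \]
where $\diag(a,a^{-1})$ lies in the identity component of the Siegel Levi and $U$ is small enough. The pairs in $V^2$ with Gram matrix $d_\eps Q_0$ form one $G(F)$-orbit. It contains $x_\eps=(e,d_\eps e')$, whose stabiliser is $G_0$, and $x_\eps\diag(a,a^{-1})=t(a)x_\eps$. Unfolding, which is justified by the rapid decay of $f$, gives
\begin{equation}\label{eq:unfold}
\cZ(\theta_\eps(\varphi,f))=\int_{G_0(\AA)\bs G(\AA)}\varphi(g^{-1}x_\eps)\,\chi_\eps(g)\,\mathcal P_\eps(gf)\dd g.
\end{equation}

Take $f=\iota(v\otimes w)$ with $\iota\in\cM^J$. By Lemma \ref{lem:test}, if $\mathcal P_\eps\circ\iota\neq0$ then it is the tensor product of $p_\eps(\iota;-)$ with two archimedean functionals. The $\tau$-th of these takes the value 1 on $v^{J_\tau}$, and depends only on $(\eps_\tau,J_\tau)$. So the right side of \eqref{eq:unfold} is the product of two archimedean integrals, which are not identically zero, and
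\[ \Lambda_\eps(\iota;\varphi_\f,w)=\int_{G_0(\Af)\bs G(\Af)}\varphi_\f(g^{-1}x_\eps)\,\chi_\eps(g)\,p_\eps(\iota;gw)\dd g. \]
The last integral is a finite sum, since the orbit of $x_\eps$ is closed.

Let $\vartheta_\eps:\omega_{\eps,\f}\otimes\Pi_\f\to\Sigma_\f$ be the finite part of the theta lift, which is unique up to a scalar. We conclude that
\[ \Lambda_\eps(\iota;-)=\beta_\eps(\iota)\circ\vartheta_\eps \]
for a functional $\beta_\eps(\iota)\in\Sigma_\f^*$. If $\cZ$ is non-zero on $\Sigma^I$, then it is a pure tensor, and the four functionals $\beta_\eps(\iota^{\eps I})$ are non-zero multiples of its finite component.

\subsection{Test data}

For $v\notin S$, let $\mathcal L_v\subset V(F_v)$ be the standard lattice. If $v\nmid d_\eps$, let $\varphi_{\eps,v}$ be the indicator function of $\mathcal L_v^2$. If $v\mid d_\eps$, let $\varphi_{\eps,v}$ be the function on $\mathcal L_v^2$ which takes the value $\chi_\eps(k)$ on pairs congruent to $k(e,e_1)$ modulo $v$, for $k\in G(\cO_v)$, and vanishes elsewhere.

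\begin{lemma}
The function $\varphi_{\eps,v}$ is well-defined, and fixed by $\Sp_4(\cO_v)$ under $\omega_\eps$.
\end{lemma}

\begin{proof}
Only $v\mid d_\eps$ needs comment. The group $\Sp_4(\cO_v)$ preserves the space of functions on $(\mathcal L_v/v\mathcal L_v)^2$. The pairs spanning an isotropic plane form one orbit under $G(\cO_v/v)$, with unipotent stabiliser. The stabiliser of any other pair contains the special orthogonal group of a non-degenerate plane, on which $\chi_\eps$ is non-trivial. So the $\chi_\eps$-eigenspace is the line spanned by $\varphi_{\eps,v}$. The perfect group $\Sp_4(\cO_v)$ acts trivially on this line.
\end{proof}

The split Bessel period $B_{\eps,e_0}$ on $\Pi$ is Novodvorsky's integral at the centre \cite[\S8.2]{LPSZ}. Take Whittaker functions $W_v$ for the simple root groups $n(Fe_0)$ and the opposite of $n(Fe_1')$. Then $B_{\eps,e_0}$ is the product, regularised by $L(\frac12,\Pi\otimes\chi_\eps)$, of the non-zero convergent integrals
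\[ Z_v(W_v,\chi_\eps)=\int_{F_v^\times}\int_{F_v}W_v\big(s(a)n(xe_1')\big)\,\chi_\eps(a)|a|^{-1}\dd x\dd^\times a. \]

For a Schwartz function $\varphi$ on $V^2$ over a set of finite places, put
\[ \Phi^\varphi_g(T)=\int\varphi\big(g^{-1}e,\ g^{-1}(T+ce)\big)\,\psi(c)\dd c\qquad(T\in V_0). \]
This vanishes unless $g$ lies in a compact subset of $G_0N\bs G$. We fix a real algebraic vector $w\in\Pi_\f$, spherical outside $S$. We also fix a function $\varphi_S$ on $V(F_S)^2$ with real algebraic values, satisfying $\varphi_S(-x_1,x_2)=\pm\varphi_S(x_1,x_2)$. Such data span everything at $S$, so we can arrange that
\begin{equation}\label{eq:Sdata}
\int_{G_{e_0}N\bs G(F_S)}\Phi_g^{\varphi_S}(e_0)\,Z_S(gw_S,1)\dd g\neq0.
\end{equation}
Choose square roots $t_\eps\in F_S^\times$ of the $d_\eps$. For $\eps,I\in E$, define
\[ \varphi_{\eps,I}=\varphi_S\big(\,\cdot\,/t_\eps t_I\big)\otimes\bigotimes_{v\notin S}\varphi_{\eps,v},\qquad
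T_{\eps,I}=\begin{cases}e_1+\frac12d_\eps d_I\,e_1'&\text{if }\eps\neq I,\\ e_1+d_\eps e_0&\text{if }\eps=I.\end{cases} \]
In both cases $T=T_{\eps,I}$ satisfies $(T,T)=d_\eps d_I$. With $\Phi_g$ formed from the $S$-component of $\varphi_{\eps,I}$, put
\[ a(\eps,I;\iota)=\int_{G_TN\bs G(F_S)}\Phi_g(T)\,\cB_{\eps,T}(\iota;gw)\dd g,\qquad a(\eps,I)=a(\eps,I;\iota^{\eps I}). \]

\begin{proposition}\label{prop:a}\
\begin{enumerate}[(i)]
\item We have $a(\eps,I)=a(I,\eps)$.
\item The numbers $a(\eps,I)$ are either all real or all purely imaginary.
\item There are $C\neq0$ and signs $\eta(\pm)$ such that $a(\eps,\eps)\doteq C\,\eta(\eps_1)\eta(\eps_2)\,L_\eps$.
\item If $\iota\in\cM^J$ with $J\neq(+,+)$, then $a(\eps,\eps;\iota)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The data at $S$ and the vector $T$ are symmetric in $\eps$ and $I$. Spinor norms of $G_T$ are norms from $F(\sqrt{d_\eps d_I})$, so $\chi_\eps=\chi_I$ on $G_T(\AA)$. If $\eps_\tau\neq I_\tau$, the form is holomorphic at $\tau$. By our convention on the cone, only the identity component of $G_0(F_\tau)$ then contributes to $\cB$, and both characters are trivial there.

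(ii) Let $\omega(\iota)$ and $w'\in\Pi_\f$ be real, and let $f=\iota(v^J\otimes w')$. Evaluating the identity $\bar\omega=c_1c_2\omega$ on $X_0\otimes u$ at both places gives $\overline{f(g)}=f(g\,t(-1)_\infty)$. Since $f_{-T}(g)=f_T(t(-1)g)$, we get $\overline{\cB_{\eps,T}(\iota;w')}=\cB_{\eps,T}(\iota;t(-1)w')$. Moreover $\overline{\Phi_g(T)}=\pm\Phi_{t(-1)g}(T)$, where the sign is the parity of $\varphi_S$. So $\overline{a(\eps,I)}=\pm a(\eps,I)$ with this fixed sign.

(iii) Write $d=d_\eps$. Let $n_0\in G_0(F)$ be the unipotent element which fixes $e_1$ and sends $e_0+e_1$ to $e_0$. Put $\gamma=n_0t(d)s(d)$. Then $\gamma(e,T)=d\cdot(e,e_0)$ and $B_{\eps,T}(f)=B_{\eps,e_0}(\gamma f)$. So $a(\eps,\eps)$ is a fixed constant times an Euler product.

At $S$, the substitution $g\mapsto\gamma^{-1}g$ gives a positive algebraic multiple of \eqref{eq:Sdata}. At $v\notin S$ with $v\nmid d$, we get the local $L$-factor.

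Let $v\mid d$, with residue field of size $q$, and let $W_v$ be spherical with $W_v(1)=1$. Since $n_0^{-1}e_1'=e_1'-e_0-\frac12e_1$, the local factor is
\[ \iint\psi(-x)\,W_v\big(s(a)n(xe_1')\,t(d)s(d)\big)\,\chi_\eps(a)|a|^{-1}\dd x\dd^\times a. \]
The region $|x|\leq1$ contributes nothing, as $\chi_\eps$ is ramified. For $|x|>1$, the Iwasawa decomposition turns the Whittaker value into $\psi(\pm a/x)\,W_v(s(ad/x)t(dx))$, with a universal sign. This vanishes unless $|x|=q$ and $|a|\leq q^2$, and only $|a|=q^2$ survives integration against $\chi_\eps$. What remains is $\chi_{\eps,v}(\pm1)$ times a positive multiple of the square of a quadratic Gauss sum. So the factor is $\doteq\chi_{\eps,v}(-1)^n$, for a universal integer $n$. By the product formula, these factors contribute $(\eps_1\eps_2)^n$ in total.

At a real place, the archimedean integral in $\cB$ defines an $\fl$-eigenfunctional on $D^+$. It is non-zero: we can localise the integrand near any point by the real analogue of \eqref{eq:mult}, since $(h,a)\mapsto ah^{-1}e_0$ is injective on $G_{e_0}\bs G_0\times\RR_{>0}$. By Lemma \ref{lem:test} it is non-zero on $v^+$. Whittaker functions of $D^+$ live on one component of $G(\RR)$, so the functionals for $\eps_\tau=+$ and $\eps_\tau=-$ agree up to sign. Finally, $\gamma_\tau$ lies in the identity component of the Siegel Levi if $\eps_\tau=+$, and in its translate by $k_0$ otherwise; and $k_0v^+=\pm v^+$. The resulting sign is the same function of $\eps_\tau$ at both places. This proves (iii).

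(iv) Here $(T,T)$ is totally positive, while the form is holomorphic at one place.
\end{proof}

\subsection{A formula of Kohnen--Zagier type}

Let $\mathsf w\in\Mp_4(\Af)$ lift the reflection in $2\alpha_2$, chosen so that
\[ \omega_\eps(\mathsf w)\varphi(x_1,x_2)=\zeta_\eps\int_{V(\Af)}\varphi(x_1,z)\,\psi\big((x_2,z)/d_\eps\big)\dd z \]
for a root of unity $\zeta_\eps$. Let $A_{I,\fn}$ be the idempotent in the Hecke algebra of $U_{2\alpha_2}(\Af)$ which projects onto the characters $\psi(db/2)$ with $d\in d_IU^2+\fn\widehat\cO$. For $\beta\in\Sigma_\f^*$ and $\mathsf s\in\Sigma_\f$, put
\[ \mathcal W_I(\beta,\mathsf s)=\lim_\fn\int_{\Af}\beta\big(\lambda(b)\,\mathsf w\,A_{I,\fn}\,\mathsf s\big)\dd b, \]
whenever this exists. This definition does not refer to any theta lift.

\begin{proposition}\label{prop:KZ}
If $U$ is small enough, then for all $\eps,I,J\in E$ and $\iota\in\cM^J$ we have
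\[ \mathcal W_I\big(\beta_\eps(\iota),\vartheta_\eps(\varphi_{\eps,I},w)\big)\doteq\zeta_\eps\,a(\eps,I;\iota). \]
\end{proposition}

\begin{proof}
We have $\omega_\eps(\lambda(b))\varphi(x_1,x_2)=\varphi(x_1,x_2+bx_1)$. In the definition of $\Lambda_\eps$, integrate first over $N$ and over $b$; all the integrands have compact support. The second argument then runs over the vectors $d_\eps(e'-y)+b'e$, with $y\in V_0(\Af)$ and $b'\in\Af$. By Fourier inversion,
\[ \iint\omega_\eps(\mathsf w)\varphi\big(g^{-1}e,\ g^{-1}(d_\eps(e'-y)+b'e)\big)\,\psi((T',y))\dd y\dd b'\doteq\zeta_\eps\,\Phi_g^\varphi(T'). \]
Hence
\[ \int_{\Af}\Lambda_\eps\big(\iota;\omega_\eps(\lambda(b)\mathsf w)\varphi,w\big)\dd b\doteq\zeta_\eps\int_{G_0N\bs G(\Af)}\chi_\eps(g)\,p_\eps\big(\iota;[\Phi^\varphi_g]gw\big)\dd g. \]
The right side is a finite sum. We choose $U$ to fix all the vectors occurring in it, for all $\varphi=\varphi_{\eps,I}$.

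Applying $A_{I,\fn}$ to $\varphi$ multiplies $\Phi_g^\varphi(T')$ by the indicator function of $(T',T')\in d_\eps(d_IU^2+\fn\widehat\cO)$. By Lemma \ref{lem:limit}, the limit is a positive algebraic multiple of
\[ \zeta_\eps\int_{G_TN\bs G(\Af)}\Phi_g^\varphi(T)\,\chi_\eps(g)\,\cB_{\eps,T}(\iota;gw)\dd g,\qquad T=T_{\eps,I}. \]

It remains to see that the places $v\notin S$ contribute only volumes. The integrand is right $G(\cO_v)$-invariant, so take $g=ht(a)$ with $h\in G_0(F_v)$. The support of $\varphi_{\eps,v}$ forces $|a|\geq1$ and $h^{-1}T\in\mathcal L_v$, and the integral over $c$ forces $|a|\leq1$. The vector $h^{-1}T$ is primitive. This is automatic if $v^2\nmid d_\eps d_I$; otherwise $\eps=I$, and it follows from the support of $\varphi_{\eps,v}$. Primitive vectors of given length form one $G_0(\cO_v)$-orbit, so only the identity double coset contributes. There the Schwartz function takes the value 1, since $T\equiv e_1\pmod v$ for $v\mid d_\eps$.
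\end{proof}

By Proposition \ref{prop:a}(iii), the vector $\vartheta_\eps(\varphi_{\eps,\eps},w)$ is non-zero, and it is spherical outside $S$. At $S$, the map $\varphi\mapsto\varphi(\cdot/t_\eps)$ is an isomorphism from $\omega_1$ to $\omega_\eps$. So we can normalise the $\vartheta_\eps$ in such a way that
\[ \mathsf s_I=\vartheta_\eps(\varphi_{\eps,I},w)\quad\text{is independent of }\eps. \]

\begin{theorem}\label{thm:compare}
There are linearly independent functionals $\beta^I\in\Sigma_\f^*$, for $I\in E$, and a $\Qb$-structure $W$ on their span, with the following properties.
\begin{enumerate}[(i)]
\item For each $\eps$ there is an isomorphism $H_\eps\to W$ whose complexification sends the projection of $\omega(\iota^{\eps I})$ to a multiple $\mu(\eps,I)\beta^I$.
\item We have
\[ \mu(\eps,I)=z_\eps\cdot k(\eps_1,I_1)\,k(\eps_2,I_2)\cdot\sigma(\eps,I), \]
where $z_\eps\in\CC^\times$, $k(\pm,\pm)\in\RR^\times$, and $\sigma$ is a symmetric matrix of signs with $\sigma(\eps,\eps)=1$.
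\item For all $\eps,\eps'$ we have
\[ \frac{\mu(\eps,\eps)\,\mu(\eps,\eps')}{\mu(\eps',\eps)\,\mu(\eps',\eps')}\sim\frac{L_\eps}{L_{\eps'}}. \]
\end{enumerate}
\end{theorem}

\begin{proof}
Propositions \ref{prop:a}(iii) and \ref{prop:KZ} show that $\beta_I(\iota^{++})\neq0$. So $\cZ$ is non-zero on each $\Sigma^I$. Let $\beta^I$ be its finite component, taken with respect to a unitary embedding of $\Sigma^I$ and a fixed functional on each of $\Sigma^\pm$. By \S\ref{sec:beta}, $\beta_\eps(\iota^{\eps I})=\mu(\eps,I)\beta^I$ with $\mu(\eps,I)\neq0$.

Proposition \ref{prop:KZ} with $\eps=I$, and Proposition \ref{prop:a}(iv), give $\mathcal W_I(\beta^{I'},\mathsf s_I)=0$ for $I'\neq I$, while $y_I=\mathcal W_I(\beta^I,\mathsf s_I)$ is non-zero. So the $\beta^I$ are linearly independent, and
\begin{equation}\label{eq:KZ}
\mu(\eps,I)\,y_I\doteq\zeta_\eps\,a(\eps,I).
\end{equation}
Part (iii) follows from \eqref{eq:KZ} and Proposition \ref{prop:a}(i),(iii).

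For (i), let $W$ consist of the functionals in $\bigoplus\CC\beta^I$ which take algebraic values on all translates of $\mathsf s_{++}$. Algebraic-valued functions which are independent over $\Qb$ are independent over $\CC$, so $\dim_{\Qb}W\leq4$. The Weil representation preserves algebraic-valued Schwartz functions. Hence, by Proposition \ref{prop:cycle}, the isomorphism $H_\eps\otimes\CC\to\bigoplus\CC\beta^I$ defined by $\beta_\eps$ sends $H_\eps$ into $W$. Comparing dimensions, its image is $W$.

For (ii), we treat absolute values and arguments separately. By (T2), with unitary local theta maps at the real places, the lift $\theta_\eps$ scales norms by a factor independent of $J$. After rescaling by $|d_\eps|_\tau^{1/2}$, the $\tau$-th archimedean integral in \eqref{eq:unfold} depends only on $(\eps_\tau,J_\tau)$. Hence $|\mu(\eps,I)|$ is a function of $\eps$ times $k(\eps_1,I_1)k(\eps_2,I_2)$, for some positive function $k$.

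By \eqref{eq:KZ} and Proposition \ref{prop:a}(ii), the phase of $\mu(\eps,I)$ is the product of a function of $\eps$, a function of $I$, and the sign of $a(\eps,I)/C$. We absorb the first into $z_\eps$ and the second into $\beta^I$. The sign is symmetric, and equals $\eta(\eps_1)\eta(\eps_2)$ on the diagonal since $L_\eps>0$. Multiplying $k(+,+)$ by $\eta(+)$ and $k(-,-)$ by $\eta(-)$, we obtain (ii).
\end{proof}

\section{Petersson norms}\label{sec:norms}

In this section we express $\|\omega_{--}\|$ and $\|\omega_{++}\|$ in terms of $L$-values. Fix $\eps\in E$, and put $\mathcal X(\Pi)=L_\eps L_{-\eps}$.

\subsection{The holomorphic class}

\begin{proposition}\label{prop:hol}
We have $\|\omega_{--}\|^2\sim\pi^{-2}L(1,\Pi,\Ad)/\mathcal X(\Pi)$.
\end{proposition}

\begin{proof}
Let $T=T_{\eps,-\eps}$, and let $\chi_T$ be the character of the CM extension $F(\sqrt{d_\eps d_{-\eps}})$. By \eqref{eq:KZ}, $B_{\eps,T}$ is non-zero on $\Pi^{--}$. The theorem of Furusawa and Morimoto \cite[Theorem 1]{FM} applies to any tempered cuspidal representation, discrete series at infinity, with a non-zero special Bessel period. If each $G_T(F_\tau)$ has volume 1, it gives
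\[ \frac{|B_{\eps,T}(f)|^2}{\langle f,f\rangle}\sim\frac{\zeta_F(2)\zeta_F(4)\,\mathcal X(\Pi)}{L(1,\Pi,\Ad)\,L(1,\chi_T)}\prod_v\alpha_v. \]
Here $\langle f,f\rangle$ uses the Tamagawa measure, and $v$ runs over the real places and finitely many finite ones. The factor $\alpha_v$ is the integral of the normalised matrix coefficient of $f_v$ over $G_TN$, against the Bessel character.

Take $f=\iota(v^{--}\otimes w')$, with $w'$ algebraic and factorisable and $B_{\eps,T}(f)\neq0$. We normalise $\iota$ so that the associated Hilbert--Siegel modular forms have algebraic Fourier coefficients, and translate at infinity so that $T$ becomes the identity matrix. Then $|B_{\eps,T}(f)|^2\sim e^{-16\pi}$.

The finite $\alpha_v$ are algebraic. Indeed, $\alpha_v$ is an absolutely convergent integral over $G_T(F_v)\times\{y:|(T,y)|\leq c\}$, for large $c$ \cite[\S5.1]{Wa}. By Casselman's asymptotics, on each of finitely many semialgebraic pieces the integrand is an exponential polynomial in the Cartan invariants, with algebraic data. So Denef's rationality theorem \cite{Den} applies.

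At a real place, put $k_i=r_i+3$ and $k=k_1+k_2$. The matrix coefficient at the symmetric matrix $b$ is $\det(Z)^{-k_2}p(Z^{-1})$, where $Z=1-ib/2$ and $p$ is homogeneous of degree $k_1-k_2$ with algebraic coefficients. By Gindikin's formula \cite[Ch.~VII]{FK}, this is the Laplace transform of $\pi^{-1}\det(Y)^{k_2-3/2}p^*(Y)$ on the positive cone, where $p^*$ is another polynomial of the same kind. Fourier inversion at $Y=4\pi$ gives $\alpha_\tau\sim\pi^3\cdot\pi^{-1}\cdot\pi^{k-3}e^{-8\pi}$.

Since $\zeta_F(2)\zeta_F(4)\sim\pi^{12}$ and $L(1,\chi_T)\sim\pi^2$, we obtain
\[ \langle f,f\rangle\sim\pi^{-2k-8}L(1,\Pi,\Ad)/\mathcal X(\Pi). \]
The Tamagawa measure is $\sim\pi^{-6}$ times the standard invariant measure on the product of two Siegel spaces. By the $q$-expansion principle, the algebraic de Rham class with weight zero coefficients is $(2\pi i)^k$ times the class of the modular form. So $\|\omega_{--}\|^2\sim\pi^{2k+6}\langle f,f\rangle$.
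\end{proof}

\subsection{The generic class}

In this subsection $\Pi$ may also be a globally generic Yoshida lift of the same weight. The letters $C_i$ denote non-zero constants depending only on $F$ and $(r_1,r_2)$.

Let $\omega'$ be a multiple of $\bar\omega_{++}$ which is $\Qb$-rational in coherent cohomology. Serre duality gives $\|\omega_{++}\|\,\|\omega'\|\sim\pi^6$. Let $\Omega^W\omega'$ be the class of the Whittaker-normalised newform. Chen \cite[Theorem 1.1]{Ch} proves, for stable and endoscopic $\Pi$ alike, that the Petersson norm of this newform is an algebraic multiple of the completed value $L(1,\Pi,\Ad)/\zeta_F(2)\zeta_F(4)$. So
\begin{equation}\label{eq:chen}
|\Omega^W|^2\,\|\omega'\|^2\sim C_1\,L(1,\Pi,\Ad).
\end{equation}

Put $j_0=\frac{r_1-r_2}2$ and $G'=(\GL_2\times_{\GL_1}\GL_2)/\GL_1\subset G$. We pair $\omega'$ with the pushforward from $G'$ of a product of holomorphic Hilbert Eisenstein series of parallel weights $1+j_0+j$ and $1+j_0-j$, with algebraic Fourier coefficients. The result is algebraic. As in \cite[\S5.4]{LPSZ}, it is given by the global zeta integral of \cite[\S9]{LPSZ}, which is unfolded there over any number field. The finite local factors can be made algebraic and non-zero \cite[\S8.3]{LPSZ}, and the real ones are the $\Gamma$-factors, by Moriyama's formula \cite[\S8.5]{LPSZ}. Thus, for $|j|\leq j_0$,
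\begin{equation}\label{eq:twovar}
L(\tfrac12+j_0,\Pi\otimes\chi')\,L(\tfrac12+j,\Pi\otimes\chi)\in\Qb\cdot\pi^{4j}\,C_2\,\Omega^W
\end{equation}
whenever $(-1)^{j_0}\chi'_\tau(-1)=-(-1)^j\chi_\tau(-1)$ for both $\tau$.

For our original $\Pi$, the first factor can be made non-zero for either sign at each place. This follows from the Euler product if $j_0>0$, and from Corollary \ref{cor:theta} if $j_0=0$. Dividing two instances of \eqref{eq:twovar} gives
\begin{equation}\label{eq:crit}
L(\tfrac12+j,\Pi\otimes\chi)\in\Qb\cdot\pi^{4j}L_\eps\qquad\text{if }\eps_\tau=(-1)^j\chi_\tau(-1).
\end{equation}
Hence $\mathcal X(\Pi)\sim\pi^{-4j_0}C_2\Omega^W$. Together with \eqref{eq:chen}, this gives
\begin{equation}\label{eq:C3}
\|\omega_{++}\|^2\sim C_3\,|\mathcal X(\Pi)|^2/L(1,\Pi,\Ad).
\end{equation}
The same holds for a Yoshida lift, provided it has two non-zero central twists of opposite signs, whose product we call $\mathcal X(\Pi)$.

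\begin{proposition}\label{prop:gen}
We have $C_3\sim\pi^{10}$.
\end{proposition}

\begin{proof}
Let $f$ and $g$ be base changes to $F$ of non-CM elliptic newforms with trivial character, of weights $r_1+r_2+4$ and $l=r_1-r_2+2$. Let $\Pi$ be their generic Yoshida lift. It has the required twists by Rohrlich's theorem \cite{Ro}. Let $\omega_g$ be the algebraic holomorphic class of $g$, with weight zero coefficients. Shimura's results \cite{Sh} give
\[ \|\omega_g\|^2\sim\mathcal X(g),\quad L(1,g,\Ad)\sim\pi^2\mathcal X(g),\quad L(1,f,\Ad)\sim L(1,f\times g)\sim\pi^2\mathcal X(f). \]
So $\mathcal X(\Pi)=\mathcal X(f)\mathcal X(g)$ and $L(1,\Pi,\Ad)\sim\pi^6\mathcal X(f)^2\mathcal X(g)$. It is therefore enough to show that $\|\omega_{++}\|^2\sim\pi^4\|\omega_g\|^2$.

The components of the Shimura variety of $G'$ are products $Y_1\times Y_2$ of Hilbert modular surfaces. Restrict to one of them, project $V_r$ onto $1\boxtimes\Sym^{l-2}$, and take the component in $H^4_c(Y_1)\otimes H^2_c(Y_2)[g]$, as in \cite{Sw}. We claim that this map is non-zero on some translate of $\omega_{++}$.

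The image is given by the period of $\phi\cdot(1\boxtimes\bar g)$ over $[G']$. At each real place, $\phi$ is the value of $\xi^+$ on the tensor product of two vectors. One is a product of three root vectors of $G'$, lying in $\bigwedge^2\fp^+\otimes\fp^-$. The other is a Cartan product in $V_r$ of $r_1-r_2$ vectors of $K$-type $(1,0)$ and $r_2$ vectors of $K$-type $(1,-1)$. So $\phi$ is a Cartan product of non-zero vectors, hence a non-zero vector of weight $(0,l)$ in the minimal $K$-type. The period is the residue at $s=1$ of Novodvorsky's integral for $L(s,\Pi\times g)$. This $L$-function has a pole there, and the archimedean factors are non-zero by Moriyama's formula. This proves the claim.

The map respects complex conjugation and the algebraic structure on the graded pieces of the Hodge filtration. So it preserves the number $\nu$ defined by $\bar\omega_{++}=\nu\omega'$, modulo $\Qb^\times$. On the sixfold $|\nu|\sim\|\omega_{++}\|^2/\pi^6$, and on the surface $|\nu|\sim\|\omega_g\|^2/\pi^2$.
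\end{proof}

Combining \eqref{eq:C3} with Propositions \ref{prop:hol} and \ref{prop:gen}, we obtain for our original $\Pi$ the relation
\begin{equation}\label{eq:product}
\|\omega_{++}\|^2\,\|\omega_{--}\|^2\sim\pi^8L_\eps L_{-\eps}.
\end{equation}

\section{Factorisation of the periods}\label{sec:final}

\subsection{The period matrices}

Let $R\in\GL_4(\CC)$ be the matrix whose $I$-th column gives the coordinates of $\beta^I$ in a basis of $W$.

\begin{proposition}\label{prop:W}
For a suitable basis of $W$, we have $R=(R_1\otimes R_2)D$, with $R_\tau\in\GL_2(\CC)$ and $D$ a diagonal matrix of signs. Moreover $z_{++}z_{--}\sim z_{+-}z_{-+}$.
\end{proposition}

\begin{proof}
Each $c_\tau$ reverses the orientation, so Poincar\'e duality pairs $H_\eps$ perfectly with $H_{-\eps}$. By Theorem \ref{thm:compare}(i), it gives a non-degenerate $\Qb$-bilinear form $b_\eps$ on $W$. By \eqref{eq:poincare}, $b_\eps(\beta^I,\beta^{I'})=0$ unless $I'=-I$, and
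\[ b_\eps(\beta^I,\beta^{-I})=\frac{\eps_1\eps_2}4\cdot\frac{\kappa(\eps_1I_1)\,\kappa(\eps_2I_2)}{\mu(\eps,I)\,\mu(-\eps,-I)}. \]
Put
\[ x=\frac{\kappa(+)}{\kappa(-)}\cdot\frac{k(+,-)\,k(-,+)}{k(+,+)\,k(-,-)}\in\RR^\times. \]
By Theorem \ref{thm:compare}(ii), there is a constant $C'$ independent of $\eps$ such that
\begin{equation}\label{eq:form}
b_\eps(\beta^I,\beta^{-I})=\frac{\eps_1\eps_2\,C'}{z_\eps z_{-\eps}}\times\begin{cases}x^2&\text{if }I=\eps,\\1&\text{if }I=-\eps,\\\pm x&\text{otherwise.}\end{cases}
\end{equation}
The endomorphism $b_\eps^{-1}\,{}^tb_\eps$ of $W$ is diagonal in the basis $\beta^I$. Its eigenvalues are $x^{\pm2}$ on $\beta^\eps$ and $\beta^{-\eps}$, and a common sign on the other two vectors. So $x$ is algebraic. The eigenvalues of $b_{+-}^{-1}b_{++}$ are algebraic too, which gives $z_{++}z_{--}\sim z_{+-}z_{-+}$.

Suppose that some $b_\eps$ is symmetric. Then $x^2=1$. After changing the signs of some $\beta^I$, the quadratic form of $b_\eps$ is a multiple of the determinant $X_{++}X_{--}-X_{+-}X_{-+}$. Choose a basis of $W$ in which it is also the determinant. Then $R$ is a similitude of this form. Exchanging two basis vectors if necessary, $R$ lies in the identity component of the similitude group, which consists of the Kronecker products.

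Suppose instead that no $b_\eps$ is symmetric. We claim that the lines through $\beta^\eps$ and $\beta^{-\eps}$ are defined over $\Qb$. If $x^2\neq1$, then since $x^2>0$ they are eigenspaces of $b_\eps^{-1}\,{}^tb_\eps$. If $x^2=1$, their span is the $+1$-eigenspace, and they are the two isotropic lines of the symmetric form on it. So we can take $R=\diag(R_I)$. By \eqref{eq:form} we have $R_{++}R_{--}\sim R_{+-}R_{-+}$. Rescaling one basis vector makes this an equality, and then $R$ is a Kronecker product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $\omega_J=\lambda_J\,\omega(\iota^J)$ with $\lambda_J\in\RR^\times$. By \eqref{eq:poincare} and our normalisation, $|\lambda_{++}\lambda_{--}|=|\lambda_{+-}\lambda_{-+}|$. So $\diag(\lambda_J)$ is a Kronecker product up to signs.

Transport the basis of $W$ to $H_\eps$. Then $\Per_\eps=R\cdot M_\eps\cdot\diag(\lambda_J)$, where $M_\eps$ is the monomial matrix with entry $\mu(\eps,I)$ in position $(I,\eps I)$. By Theorem \ref{thm:compare}(ii), up to signs we have $M_\eps=z_\eps\,M^{\eps_1}\otimes M^{\eps_2}$, with $M^+$ diagonal and $M^-$ antidiagonal.

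By Proposition \ref{prop:W}, after rescaling the basis of one $H_\eps$ we can write $z_\eps=z_1^{\eps_1}z_2^{\eps_2}$ for four numbers $z_\tau^\pm$. Diagonal matrices of signs can be moved to the right past monomial matrices, and the theorem follows.
\end{proof}

\subsection{The critical values}

\begin{proof}[Proof of Theorem \ref{thmB}]
The formula for $\Per_\eps$ above shows that
\[ \Omega^\eps\sim C''z_\eps^2\prod_\tau k(\eps_\tau,+)\,k(\eps_\tau,-), \]
with $C''$ independent of $\eps$. If $\eps$ and $\eps'$ differ at exactly one place, then $\Omega^\eps/\Omega^{\eps'}$ is therefore equivalent to the ratio in Theorem \ref{thm:compare}(iii). So $\Omega^\eps\sim C_0L_\eps$ for a constant $C_0$ independent of $\eps$.

On the other hand, Poincar\'e duality between $H_\eps$ and $H_{-\eps}$ gives
\[ \det\Per_\eps\cdot\det\Per_{-\eps}\sim\prod_J\|\omega_J\|^2=\|\omega_{++}\|^4\|\omega_{--}\|^4. \]
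By \eqref{eq:product}, it follows that $\Omega^\eps\Omega^{-\eps}\sim\pi^8L_\eps L_{-\eps}$. Hence $C_0\sim\pi^4$, and $L_\eps\sim\pi^{-4}\Omega^\eps$. The theorem now follows from \eqref{eq:crit} and Corollary \ref{cor:theta}.
\end{proof}

\end{document}
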